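\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ask}{\mathrm{Ask}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\Ev}{\mathrm{Ev}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\coNP}{\mathsf{coNP}}
\newcommand{\NPpoly}{\mathsf{NP}/\mathsf{poly}}
\newcommand{\Ppoly}{\mathsf{P}/\mathsf{poly}}
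\newcommand{\UNSAT}{\mathsf{UNSAT}}
\newcommand{\D}{\mathcal D}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\setlist{itemsep=3pt,topsep=5pt,leftmargin=2.4em}
\numberwithin{equation}{section}
\title{Near-Quadratic Barriers for\\Parallel Witness Finding}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
A satisfying assignment of a circuit on $n$ variables can be found
with $O(n^2)$ nonadaptive queries to an $\NP$ oracle, by running
Valiant--Vazirani isolation at every scale at once. This count is
known to be optimal for black-box algorithms. We prove that its
exponent is optimal for all efficient algorithms, including those that
read the circuit and ask arbitrary $\NP$ questions, unless the
polynomial hierarchy collapses. If a randomized nonuniform
polynomial-size algorithm finds a satisfying assignment with
probability $p$ using $Q$ nonadaptive queries, where
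$1\le Q\le pn^{2-\varepsilon}$, then $\coNP\subseteq\NPpoly$.
Conversely, that inclusion makes $n$ queries sufficient. For $d$-CNF
formulas we obtain the exponent $2-1/d$, for every $d\ge3$. When the
circuit may have auxiliary variables that need not be output, the
barrier is $\Omega(n^2/\log n)$ at constant success probability.
Witness isolation, with any form of output, is the special case $Q=n$.
The proof measures how many distinct witnesses can be decoded along an
increasing chain of oracle replies.
\end{abstract}

\section{Introduction}\label{sec:intro}

With an $\NP$ oracle, one can find a satisfying assignment of a
circuit $H$ on $n$ variables by asking $n$ questions, each chosen
after the previous reply. Ben-David, Chor, Goldreich, and Luby
\cite{BCGL} showed how to ask all questions at the same time. Their
tool is the isolation lemma of Valiant and Vazirani \cite{VV}. For the
right value of $r$, adding $r$ random linear equations to $H$ leaves
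one solution with constant probability, and $n$ parallel queries then
read its bits. Since $r$ is unknown, all of its roughly $n$ values are
tried, for a total of $O(n^2)$ queries.

Two lines of work ask whether the extra factor $n$ can be avoided.
Kawachi, Rossman, and Watanabe \cite{KRW} proved that $\Omega(n^2)$
queries are needed by black-box algorithms, which do not see the
description of $H$. The second line lets the algorithm read $H$, but
considers only the isolation step. Dell, Kabanets, van Melkebeek, and
Watanabe \cite{DKMW} proved that isolating with probability noticeably
above $2/3$ implies $\NP\subseteq\Ppoly$. Ben Daniel lowered the
threshold to $10/\log L$ on descriptions of length $L$ \cite{BDa}. For
isolators that output explicit linear equations, he lowered it to
$n^{-\delta}$ for every $\delta<1$ \cite{BDb}.

This paper drops both restrictions. The algorithm may read the
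circuit, and it need not isolate anything. Its queries can be
arbitrary, and so can the efficient procedure that turns the replies
into a witness.

\paragraph{The model.}
A circuit $H$ has $n$ \emph{witness variables} and possibly some
\emph{auxiliary variables}. We write $\Sol(H)\subseteq\bits^n$ for the
set of assignments to the witness variables that extend to a
satisfying assignment. A circuit is \emph{ordinary} if it has no
auxiliary variables. We speak of \emph{projected circuits} when
auxiliary variables are allowed.

A \emph{parallel finder} is a randomized nonuniform algorithm of size
polynomial in the description length $L$ of $H$. It writes down $Q(n)$
circuits, is told which of them are satisfiable, and outputs an
$n$-bit string. It has \emph{success} $p(n)$ on a class of inputs if,
for each $H$ in the class with $\Sol(H)\ne\emptyset$, the output lies
in $\Sol(H)$ with probability at least $p(n)$. For every $p\le1/2$,
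hashing achieves success $p$ with $O(n(1+pn))$ queries, even on
projected circuits (Proposition~\ref{prop:hash}).

\subsection{Results}

\begin{theorem}[Near-quadratic barrier]\label{thm:main}
Fix $\varepsilon>0$. Suppose a parallel finder for ordinary circuits
makes $Q(n)$ queries and has success $p(n)$, where
\begin{equation}\label{eq:main}
 1\le Q(n)\le p(n)\,n^{2-\varepsilon}
\end{equation}
for all sufficiently large $n$. Then $\coNP\subseteq\NPpoly$.
\end{theorem}

The conclusion collapses the polynomial hierarchy to its third level
\cite{Yap}. It is also the strongest conclusion available, because it
gives back a deterministic finder with $n$ queries
(Corollary~\ref{cor:equivalence}). Thus there is no intermediate
exponent: either $n$ parallel queries suffice, or $n^{2-\varepsilon}$
fail for every $\varepsilon>0$.

A superlinear barrier persists for formulas of any fixed width
$d\ge3$. For $3$-CNF formulas its exponent is $5/3$.

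\begin{theorem}[Bounded width]\label{thm:cnf}
Fix $d\ge3$ and $\varepsilon>0$. Suppose a parallel finder for $d$-CNF
formulas on $n$ variables satisfies
$1\le Q(n)\le p(n)\,n^{2-1/d-\varepsilon}$ for all sufficiently large
$n$. Then $\coNP\subseteq\NPpoly$.
\end{theorem}

The loss of $n^\varepsilon$ in Theorem~\ref{thm:main} shrinks to a
logarithm if we allow projected inputs, or if we accept a weaker
conclusion. All logarithms are to base two. Put
\[
 \beta(n,p)=\frac{n(1+pn)}{\log(2+pn)}.
\]
For constant $p$ this is $\Theta(n^2/\log n)$.

\begin{theorem}[Within a logarithm of hashing]\label{thm:log}
Consider a parallel finder with $Q(n)$ queries and success
$p(n)\ge n^{-O(1)}$.
\begin{enumerate}
\item If it works on projected circuits and
$Q(n)\le\beta(n,p(n))/288$ for all sufficiently large $n$, then
$\coNP\subseteq\NPpoly$.
\item If it works on ordinary circuits and $Q(n)=o(\beta(n,p(n)))$,
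then for every fixed $\delta>0$, unsatisfiability of length-$s$
circuits on at most $v$ variables has nondeterministic circuits of
size $(s+2)^{O(1)}2^{\delta v}$.
\end{enumerate}
\end{theorem}

The conclusion of part~2 refutes a nonuniform, co-nondeterministic
form of the exponential time hypothesis. In all three theorems the
finder is used only on inputs of length polynomial in $n$.

An isolator with success $p$ gives a finder with $n$ queries and
success $p$. So the theorems also bound isolation with arbitrary
outputs, a question raised in \cite{BDb}; see
Corollary~\ref{cor:isolation}. They extend as well to algorithms with
several rounds of queries (Corollary~\ref{cor:rounds}).

\subsection{Proof overview}\label{sec:overview}

Assume $\coNP\not\subseteq\NPpoly$. The minimax theorem provides a
distribution on unsatisfiable circuits and one on satisfiable
circuits, such that no small nondeterministic circuit is noticeably
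more likely to accept under the first. We call samples from these
distributions \emph{sources}, and we build $H$ from many independent
sources.

\paragraph{What is known about the queries.}
Replace some unsatisfiable sources by satisfiable ones. The
description of $H$ changes, and the finder may now ask entirely
different questions. There is therefore no way to compare old and new
replies one at a time, as a black-box proof would. We have only the
following fact. If lower bounds on a quantity have short certificates,
then the replacement cannot noticeably decrease its expectation.

\paragraph{A gadget that hides a pointer.}
The satisfiability pattern of the sources encodes a subcube of
$\bits^N$ and a random table. A witness contains a \emph{key} $y$ from
the subcube, together with $N$ table entries whose addresses depend on
$y$. The addresses come from an expander, so different keys read
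mostly different entries. The subcube starts as one point and doubles
$N$ times. Each doubling only turns unsatisfiable sources into
satisfiable ones. The enlarged instance does not reveal which half of
its subcube is new, so a valid key output by the finder is new with
probability $1/2$.

\paragraph{The potential.}
The true reply vector may have no short certificate, since it contains
zeros. But one can certify that a vector lies coordinatewise
\emph{below} it. Let $\Phi$ be the largest number of distinct valid
witnesses that the finder would output along an increasing chain of
vectors below the true reply. Lower bounds on $\Phi$ have
certificates. Hence its expectation survives each doubling, even
though the queries change. After the doubling, the true reply can be
appended to an old chain, and with probability at least $p/2$ it
contributes a new witness. At the end, $\Ex\Phi$ is at least about
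$pN/2$.

\paragraph{Counting chains.}
Finally make every source satisfiable, while still judging validity by
the old table. The expectation of $\Phi$ survives once more, but now
$H$ is independent of the table. There are only $(J+1)^Q$ increasing
chains of length $J$, and a chain that yields $J$ valid witnesses must
guess $\Omega(JN)$ random table entries. Taking $J$ of order $pN$
gives $Q\log(J+1)=\Omega(pN^2)$.

\paragraph{The arity.}
A solution of $H$ also contains satisfying assignments for $2N$
sources of length $\ell$, so $n=O(N\ell)$. Choosing $N$ to be a large
power of $\ell$ gives Theorem~\ref{thm:main}. In a projected circuit
those assignments are auxiliary, and $n=2N$.

\subsection{Scope and related work}

We know of no earlier superlinear lower bound for parallel witness
finding outside black-box models, under any standard assumption.
Krentel \cite{Kre} showed that logarithmically many queries imply
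$\mathsf P=\NP$, and $o(n)$ queries contradict the exponential time
hypothesis; see \cite{GK} for these facts and for the quantum version
of the problem. Such bounds try all possible replies, so they stop at
$n$. The lower bounds of \cite{KRW} are unconditional and have no
logarithmic loss, but concern black-box algorithms.

On explicit affine isolators, our results and those of \cite{BDb} are
incomparable. That paper needs success only on inputs with an affine
solution set, and concludes $\NP\subseteq\Ppoly$. For nondeterministic
isolation with success one, a collapse is due to Hemaspaandra, Naik,
Ogihara, and Selman \cite{HNOS}.

Several ingredients come from earlier work. Compiling a pool of
sources into one circuit is the strategy of \cite{DKMW,BDa,BDb}, and a
chain of randomly halved affine spaces is used in \cite{BDa}. Trading
unsatisfiable for satisfiable instances to obtain
$\coNP\subseteq\NPpoly$ goes back to Kadin \cite{Kad}. Our minimax
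formulation is in the style of Drucker \cite{Dru}, with the sampling
step of Lipton and Young \cite{LY}. The potential is a relative of the
mind-change counts of bounded-query complexity \cite{Bei}, and the
chain count is the capacity bound for write-once memories \cite{RS}.
The formula construction uses the expanders of Guruswami, Umans, and
Vadhan \cite{GUV}. Its use of wide clauses to store many instances on
few variables is in the spirit of \cite{DvM}.

\paragraph{Organization.}
Section~\ref{sec:model} sets up notation.
Sections~\ref{sec:ladder}--\ref{sec:compiler} construct the gadget,
and Section~\ref{sec:sources} constructs the source distributions.
Section~\ref{sec:transfer} contains the potential argument and proves
Theorems~\ref{thm:main} and~\ref{thm:cnf}. Theorem~\ref{thm:log} is
proved in Section~\ref{sec:closer}. Section~\ref{sec:converse} gives
upper bounds, Section~\ref{sec:extensions} treats isolation and
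several rounds, and Section~\ref{sec:limits} explains the logarithm.

\section{Model and conventions}\label{sec:model}

Circuits have bounded fan-in and may use constants. We fix standard
encodings of circuits and formulas, with a padding field so that
descriptions can be brought to a common length. A $d$-CNF formula has
at most $d$ literals per clause. The size of a nondeterministic
circuit includes its inputs and its guessed bits. We write $[m]$ for
$\{1,\ldots,m\}$ and compare binary vectors coordinatewise.

For each $L$ and $n\le L$, a finder consists of two circuits, $\Ask$
and $\Dec$. On a description $H$ and a uniform seed $\rho$, the
circuit $\Ask$ outputs $Q=Q(n)$ circuit descriptions. The \emph{true
reply} $\alpha^*\in\bits^Q$ marks those that are well formed and
satisfiable. The finder's output is $\Dec(H,\rho,\alpha^*)$. Being a
circuit, $\Dec$ also returns a string on every false reply, and we
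assume nothing about that string. The finder has \emph{degree}
$a\ge1$ if both circuits, with their inputs and outputs, have size at
most $(L+2)^a$.

Fix $1\le q\le\ell$. A \emph{source} is a string $E\in\bits^\ell$. Let
$\Ev(E,w)$ be a fixed circuit of size $\ell^{O(1)}$ which, for
$w\in\bits^q$, accepts exactly when $E$ describes a circuit on at most
$q$ variables that is satisfied by the corresponding prefix of $w$. A
source is YES if $\Ev(E,w)=1$ for some $w$, and NO otherwise. Let
$\UNSAT(\ell,q)$ be the set of NO sources. To prove
$\coNP\subseteq\NPpoly$, it suffices to give nondeterministic circuits
of size $\ell^{O(1)}$ for $\UNSAT(\ell,\ell)$ for all large $\ell$.

Given a finite set $\Omega$ of \emph{slots}, a \emph{pool} is a family
of sources $\bE=(E_\omega)_{\omega\in\Omega}$. We write $U(\bE)$ for
the set of slots that hold a YES source. Table~\ref{tab:notation}
collects the main symbols.

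\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}lp{0.72\textwidth}@{}}
\hline
Symbol & Meaning\\
\hline
$n$, $L$ & witness variables and description length of the input\\
$Q$, $p$, $a$ & queries, success, and degree of the finder\\
$\ell$, $q$ & length of a source, and cap on its variables\\
$N$, $K$, $b$ & height, weight, and candidate length of a ladder\\
$k$, $B$ & number of table cells read by a key, and choices for each\\
$\lambda$, $P$ & bits per chunk, and chunks per table cell\\
$\Lambda$ & cost of a compiler\\
$J$ & length of the chains that are counted\\
\hline
\end{tabular}
\caption{Notation.}\label{tab:notation}
\end{table}

\section{The subcube ladder}\label{sec:ladder}

We first describe the gadget without circuits. The following
definition lists the three properties that the potential argument
uses.

\begin{definition}\label{def:ladder}
Let every \emph{candidate} $x\in\bits^b$ have a support
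$\supp(x)\subseteq\Omega$, and for $U\subseteq\Omega$ put
\[
 W(U)=\{x:\supp(x)\subseteq U\}.
\]
A \emph{ladder} of height $N\ge1$ and weight $K>0$ consists of these
supports and a random chain
$U_0\subseteq U_1\subseteq\cdots\subseteq U_N\subseteq\Omega$ such
that:
\begin{enumerate}[label=(L\arabic*),leftmargin=3em]
\item $W(U_0)$ is always nonempty;
\item for $1\le t\le N$, every possible value $U$ of $U_t$, and every
$x\in W(U)$,
\[
 \Pr[\,x\in W(U_{t-1})\mid U_t=U\,]=1/2;
\]
\item for $1\le J\le N$, any $J$ distinct candidates all belong to
$W(U_N)$ with probability at most $2^{-JK}$.
\end{enumerate}
\end{definition}

Consider a map $c:\bits^N\to[B]^k$. We say that the key $y$
\emph{visits} the $k$ cells $(i,c_i(y))$ of $[k]\times[B]$. We call
$c$ an \emph{$(N,k,B)$ address map} if, for each $J\le N$, any $J$
distinct keys together visit at least $Jk/4$ cells.

\begin{lemma}[Subcube and table]\label{lem:ladder}
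Let $c$ be an $(N,k,B)$ address map, let $\lambda$ divide $N$, and let
$P\ge1$. There is a ladder of height $N$ with
\[
 K=\lambda Pk/4,\qquad b=N+\lambda Pk,
\]
in which every support has $b/\lambda$ slots.
\end{lemma}
\begin{proof}
Cut a key $y\in\bits^N$ into $\lambda$-bit chunks
$y[1],\ldots,y[N/\lambda]$. There is a \emph{key slot} $(j,u)$ for
each $j\in[N/\lambda]$ and $u\in\bits^\lambda$. There is a \emph{table
slot} $(i,\sigma,j,u)$ for each cell $(i,\sigma)$, each $j\in[P]$, and
each $u\in\bits^\lambda$. A candidate is a pair $(y,z)$, where $z$
consists of chunks $z_{i,j}\in\bits^\lambda$ for $i\in[k]$ and
$j\in[P]$. Its support is
\[
 \{(j,y[j]):j\in[N/\lambda]\}\ \cup\
 \{(i,c_i(y),j,z_{i,j}):i\in[k],\ j\in[P]\}.
\]

Choose independently a uniform key $y^*$ and a uniform table
$T:[k]\times[B]\times[P]\to\bits^\lambda$. Put
\[
 C_t=\{y:y_s=y^*_s\text{ for all }s>t\}.
\]
Let $U_t$ consist of the key slots $(j,y[j])$ with $y\in C_t$ and all
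table slots of the form $(i,\sigma,j,T(i,\sigma,j))$. These sets
increase with $t$. Since $C_t$ is the product of its projections to
the chunks,
\begin{equation}\label{eq:W}
 W(U_t)=\{(y,z):y\in C_t,\ z_{i,j}=T(i,c_i(y),j)\text{ for all }i,j\}.
\end{equation}
Property (L1) holds because $y^*\in C_0$. The set $U_t$ is a function
of $T$ and $y^*_{t+1},\ldots,y^*_N$, so it is independent of $y^*_t$.
A candidate $(y,z)\in W(U_t)$ lies in $W(U_{t-1})$ exactly when
$y_t=y^*_t$. This gives (L2).

For (L3), fix $J\le N$ distinct candidates. If two have the same key,
then by \eqref{eq:W} they cannot both lie in $W(U_N)$. Otherwise their
keys visit at least $Jk/4$ cells. Membership of all the candidates
prescribes $\lambda P$ independent uniform bits of $T$ in each visited
cell. Its probability is at most $2^{-\lambda PJk/4}$.
\end{proof}

\section{Address maps with small circuits}\label{sec:address}

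We give two constructions. The first has degree $k\le N$ and is used
for circuits. The second has a near-linear encoder and is needed only
for Theorem~\ref{thm:cnf}. Both are chosen nonuniformly.

\begin{lemma}[Linear degree]\label{lem:random}
Let $N=\lambda k$, and let $B$ be the least power of two that is at
least $16N4^\lambda$. There is an $(N,k,B)$ address map computed by a
circuit of size $(N+1)^{O(1)}$.
\end{lemma}
\begin{proof}
Put $g=k\log B$, so $N\le g=O(N\log(N+1))$. Embed the keys in
$\F_{2^g}$. Choose a uniform polynomial $f$ over this field of degree
less than $N$, and let $c(y)$ be $f(y)$ cut into $k$ symbols. Horner's
rule gives a circuit of size $O(Ng^2)$.

For $J\le N$ fixed distinct keys, the $Jk$ symbols are independent and
uniform. Reveal them in order. Whatever the history, the next symbol
names an already visited cell with probability at most $N/B$. If fewer
than $Jk/4$ cells are visited, there are at least $Jk/2$ such
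repetitions. This has probability at most
\[
 2^{Jk}(N/B)^{Jk/2}\le2^{-Jk}\,2^{-NJ}.
\]
There are at most $2^{NJ}$ sets of $J$ keys, and
$\sum_{J=1}^N2^{-Jk}<1$. Hence some $f$ works for all sets.
\end{proof}

Say that $\Gamma:X\times[\Delta]\to Y$ \emph{expands sets of size at
most $M$ by $A$} if $|\Gamma(S\times[\Delta])|\ge A|S|$ whenever
$|S|\le M$. We use two results from \cite{GUV}.
\begin{enumerate}[label=(G\arabic*),leftmargin=3em]
\item \cite[Theorem~3.3]{GUV}. Let $\F$ be a finite field, let $g$ be
an irreducible polynomial of degree $N$ over $\F$, and let $h,m$ be
positive integers. For a polynomial $f$ of degree less than $N$, put
$f_j=f^{h^j}\bmod g$. The map
\[
 (f,\xi)\mapsto(\xi,f_0(\xi),\ldots,f_{m-1}(\xi)),\qquad\xi\in\F,
\]
expands sets of size at most $h^m$ by $|\F|-(N-1)(h-1)m$.
\item \cite[Theorem~1.3]{GUV}. Fix $\theta>0$. For $2\le N\le|X|$
there is a map $\Gamma:X\times[\Delta]\to[B]$, computable in time
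polynomial in $\log|X|$, that expands sets of size at most $N$ by
$\Delta/2$. It has $\Delta=O(\log|X|\log N)^{1+1/\theta}$ and
$B\le\Delta^2N^{1+\theta}$.
\end{enumerate}

\begin{lemma}[Near-linear encoder]\label{lem:fast}
Fix $\theta>0$. For all sufficiently large $N$ there is an $(N,k,B)$
address map with $N\le k\le N^{1+\theta}$ and $B\le N^{1+\theta}$,
computed by a circuit of size at most $N^{1+\theta}$.
\end{lemma}
\begin{proof}
Fix an integer $m\ge2/\theta$. Let $h$ be the least power of two that
is at least $N^{1/m}$. Let $\F$ be the smallest field of
characteristic two with $|\F|\ge2Nhm$. Then
$|\F|=O(N^{1+\theta/2})$. Read a key $y$ as the coefficient vector of
a polynomial $f$, and put
\[
 o_\xi(y)=(f_0(\xi),\ldots,f_{m-1}(\xi))\in\F^m
\]
as in (G1). Apply (G2) with $X=\F^m$ and exponent $\theta/2$. This
gives $\Delta=(\log N)^{O(1)}$ and, for large $N$,
$B\le N^{1+\theta}$. Define
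\[
 c_{(\xi,j)}(y)=\Gamma(o_\xi(y),j)
 \qquad(\xi\in\F,\ j\in[\Delta]),
\]
so that $k=|\F|\Delta$ lies in the required range.

Let $Y$ be a set of at most $N\le h^m$ keys. By (G1),
$\sum_\xi|o_\xi(Y)|\ge|Y||\F|/2$. Each set $o_\xi(Y)$ has size at most
$N$. By (G2), the keys visit at least $|o_\xi(Y)|\Delta/2$ cells at
the positions $(\xi,1),\ldots,(\xi,\Delta)$. The total is at least
$|Y|k/4$.

The polynomials $f_j$ are obtained by $O(\log N)$ squarings modulo the
fixed polynomial $g$. Each of the $m$ polynomials is then evaluated on
all of $\F$. Fast multiplication, reduction, and multipoint evaluation
\cite[Chapters~8--10]{GG} do this with $|\F|(\log N)^{O(1)}$ gates.
The $k$ evaluations of $\Gamma$ take $(\log N)^{O(1)}$ gates each.
\end{proof}

\section{Compiling a pool}\label{sec:compiler}

Fix a ladder and source parameters $(\ell,q)$. A \emph{compiler} maps
each pool $\bE$ to a description $H(\bE)$. All its outputs have the
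same length $L$ and the same number $n\ge b$ of witness variables. We
require
\begin{equation}\label{eq:compile}
 \{(x_1,\ldots,x_b):x\in\Sol(H(\bE))\}=W(U(\bE)).
\end{equation}
The compiler has \emph{cost} $\Lambda\ge2$ if $\Lambda$ bounds $\ell$,
$L$, $N$, and $|\Omega|$, the size of a circuit computing
$\bE\mapsto H(\bE)$, and, for each fixed $U$, the size of a circuit
deciding membership in $W(U)$.

\begin{lemma}[Circuits]\label{lem:circuit}
Take the ladder of Lemma~\ref{lem:ladder} with $P=1$ and the address
map of Lemma~\ref{lem:random}. It has $K=N/4$ and $b=2N$. It admits a
compiler to ordinary circuits with $n=2N(1+q/\lambda)$, and a compiler
to projected circuits with $n=2N$. Both have cost
$(N2^\lambda\ell)^{O(1)}$, with an absolute exponent.
\end{lemma}
\begin{proof}
The variables of $H(\bE)$ are a candidate $x$ and $b/\lambda$ blocks
$w_1,\ldots,w_{b/\lambda}$ of $q$ bits each. The pool is written into
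the circuit as constants. Using the address map, the circuit lists the
slots $\omega_1,\ldots,\omega_{b/\lambda}$ of $\supp(x)$. It fetches
their sources with multiplexers and accepts if
$\Ev(E_{\omega_j},w_j)=1$ for all $j$. Suitable blocks exist exactly
when $\supp(x)\subseteq U(\bE)$, which is \eqref{eq:compile}. The
blocks are witness variables in the first compiler and auxiliary
variables in the second.

The number of slots and the circuit size are $(N2^\lambda\ell)^{O(1)}$.
The description is a fixed template into which the bits of the pool
are substituted. To decide membership in $W(U)$, apply the same
multiplexers to the indicator vector of $U$.
\end{proof}

For formulas we cannot afford one variable for each multiplexer gate.
Instead, the clauses themselves store the pool.

\begin{lemma}[Formulas]\label{lem:formula}
Fix $d\ge3$ and $0<\theta<1$, and put $\mu=d/(d-1)$. For all
sufficiently large $\ell$, with $q=\ell$, there is a ladder with
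$\ell\le N\le\ell^{O(1)}$ and $K\ge N^\mu/4$. It has a compiler of
cost $\ell^{O(1)}$ whose outputs are $d$-CNF formulas on
$n\le N^{\mu+3\theta}$ variables.
\end{lemma}
\begin{proof}
Choose a constant $C\ge1$ such that $\Ev$ has size at most $\ell^C$
for large $\ell$, and put $N=\ell^{\lceil C/\theta\rceil}$. Use the
address map of Lemma~\ref{lem:fast}, and apply Lemma~\ref{lem:ladder}
with
\[
 \lambda=1,\qquad P=\bigl\lceil N^{(1+\theta)/(d-1)}\bigr\rceil.
\]
Then $K=kP/4\ge N^\mu/4$ and $b=O(N^{\mu+3\theta/2})$. Since
$P^{d-1}\ge B$, each $\sigma\in[B]$ can be written with $d-1$ digits
$\sigma_1,\ldots,\sigma_{d-1}\in[P]$.

We first build a circuit that does not depend on the pool. Its inputs
are a candidate $x=(y,z)$ and, for each $s\in[b]$, three $\ell$-bit
blocks $e_{s,0},e_{s,1},w_s$. It accepts if
$\Ev(e_{s,x_s},w_s)=1$ for every $s$. It also computes the indicators
\[
 I_{i,r,\tau}=\one\{\text{digit $r$ of $c_i(y)$ equals $\tau$}\}
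 \qquad(i\in[k],\ r\in[d-1],\ \tau\in[P]).
\]
Its size is at most
\[
 O(b\ell^C)+N^{1+\theta}+kP(\log N)^{O(1)}=O(bN^\theta).
\]
Introduce a variable for each gate, and express the gates and
acceptance by clauses of width at most three. For large $\ell$ there
are at most $N^{\mu+3\theta}$ variables.

The remaining clauses load the blocks $e_{s,u}$ from the pool. If
$x_s$ is the key bit $y_j$, unit clauses force $e_{s,u}=E_{(j,u)}$ for
$u\in\bits$. Suppose that $x_s$ is $z_{i,j}$. For each $\sigma\in[B]$,
each $u\in\bits$, and each of the $\ell$ bit positions, add the clause
\[
 \neg I_{i,1,\sigma_1}\vee\cdots\vee\neg I_{i,d-1,\sigma_{d-1}}
 \vee\zeta,
\]
where the literal $\zeta$ says that $e_{s,u}$ agrees with
$E_{(i,\sigma,j,u)}$ at that position. This clause has width $d$. Its
indicators are all true exactly when $\sigma=c_i(y)$. Consequently
these clauses say precisely that $e_{s,u}=E_{(i,c_i(y),j,u)}$.

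Thus $e_{s,x_s}$ ranges over the sources in the slots of $\supp(x)$,
and \eqref{eq:compile} follows. The pool affects only the signs of
literals. Membership in $W(U)$ is decided as in
Lemma~\ref{lem:circuit}, and all sizes are polynomial in $\ell$.
\end{proof}

\section{Choosing the sources}\label{sec:sources}

The hardness assumption enters through one application of the minimax
theorem.

\begin{lemma}[One-sided indistinguishability]\label{lem:minimax}
Let $S\ge\ell+2$ and $0<\gamma<1$. At least one of the following
holds.
\begin{enumerate}
\item $\UNSAT(\ell,q)$ has a nondeterministic circuit of size
$(S/\gamma)^{O(1)}$.
\item There are distributions $\D_0$ on NO sources and $\D_1$ on YES
sources such that every nondeterministic circuit $C$ of size at most
$S$ satisfies
\[
 \Pr_{E\sim\D_0}[C\text{ accepts }E]
 \le\Pr_{E\sim\D_1}[C\text{ accepts }E]+\gamma.
\]
\end{enumerate}
\end{lemma}
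\begin{proof}
If there are no YES sources or no NO sources, the first alternative is
trivial. Otherwise consider a finite zero-sum game. The minimizer
chooses a NO source $E_0$ and a YES source $E_1$. The maximizer
chooses a nondeterministic circuit $C$ of size at most $S$. The payoff
is $C(E_0)-C(E_1)$, where $C(E)$ indicates acceptance.

If the value is at most $\gamma$, the two marginals of an optimal
strategy of the minimizer give the second alternative.

Otherwise there is a distribution on circuits for which
$f(E)=\Ex_C\,C(E)$ satisfies $f(E_0)-f(E_1)>\gamma$ for all pairs. So
there is a number $\tau$ with $f\ge\tau+\gamma/2$ on NO sources and
$f\le\tau-\gamma/2$ on YES sources. Sample
$m=\lceil2(\ell+2)/\gamma^2\rceil$ circuits independently. By
Hoeffding's inequality, the fraction accepting a fixed $E$ differs
from $f(E)$ by $\gamma/2$ or more with probability at most
$2e^{-m\gamma^2/2}<2^{-\ell}$. Some sample therefore has smaller error
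on every $E$. A source is then NO exactly when more than $\tau m$ of
the sampled circuits accept it. A nondeterministic circuit checks this
by guessing their certificates and counting.
\end{proof}

For $U\subseteq\Omega$, let $\D^U$ be the distribution of a pool whose
sources are independent, with $E_\omega\sim\D_1$ for $\omega\in U$ and
$E_\omega\sim\D_0$ otherwise. Such a pool always has $U(\bE)=U$.

\begin{lemma}[Monotonicity in expectation]\label{lem:monotone}
Assume the second alternative of Lemma~\ref{lem:minimax}. Let $\Psi$
map pools to $\{0,\ldots,M\}$, and suppose that each set
$\{\bE:\Psi(\bE)\ge j\}$, $j\in[M]$, has a nondeterministic circuit of
size at most $S$. Then for all $U\subseteq U'\subseteq\Omega$,
\[
 \Ex_{\bE\sim\D^U}\Psi(\bE)
 \le\Ex_{\bE\sim\D^{U'}}\Psi(\bE)+M|\Omega|\gamma.
\]
\end{lemma}
\begin{proof}
Add the slots of $U'\setminus U$ one at a time. At each step, fix the
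sources in all other slots. The circuit for $\Psi\ge j$ becomes a
circuit of size at most $S$ on one source, so its acceptance
probability drops by at most $\gamma$. Average over the fixed sources,
and sum over the steps and over $j\in[M]$.
\end{proof}

\section{From the finder to circuits for unsatisfiability}
\label{sec:transfer}

Fix a ladder, a compiler of cost $\Lambda$, and a finder of degree $a$
that makes $Q$ queries on the compiled inputs. For a pool $\bE$ and a
seed $\rho$, let $\alpha^*(\bE,\rho)$ be the true reply on $H(\bE)$.
For any $\alpha\in\bits^Q$, let $x(\bE,\rho,\alpha)$ be the candidate
formed by the first $b$ bits of $\Dec(H(\bE),\rho,\alpha)$.

For $U\subseteq\Omega$, define the \emph{potential} $\Phi(\bE,\rho,U)$
to be the largest $j\ge0$ for which there is a chain
\begin{equation}\label{eq:chain}
 \alpha^1\le\alpha^2\le\cdots\le\alpha^j\le\alpha^*(\bE,\rho)
\end{equation}
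whose candidates $x(\bE,\rho,\alpha^1),\ldots,x(\bE,\rho,\alpha^j)$
are distinct and belong to $W(U)$. The set $U$ is a separate argument
and need not equal $U(\bE)$. Distinct candidates come from distinct
vectors, so $\Phi\le Q+1$.

\begin{lemma}[Certificates]\label{lem:cert}
For fixed $\rho$, $U$, and $j\in[Q+1]$, the set of pools with
$\Phi(\bE,\rho,U)\ge j$ has a nondeterministic circuit of size
$\Lambda^{O(a)}$.
\end{lemma}
\begin{proof}
Compute $H(\bE)$ and the queries. Guess vectors
$\alpha^1\le\cdots\le\alpha^j$. For each coordinate where $\alpha^j$
is one, guess and check a satisfying assignment of that query. This is
possible exactly when $\alpha^j\le\alpha^*(\bE,\rho)$. Run $\Dec$ on
the $j$ vectors, and check that the candidates are distinct and lie in
$W(U)$.
\end{proof}

\begin{lemma}[Extending a chain]\label{lem:extend}
Let $U\subseteq U'$, and let
$\widehat x=x(\bE,\rho,\alpha^*(\bE,\rho))$. Then
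\[
 \Phi(\bE,\rho,U')\ge\Phi(\bE,\rho,U)
 +\one\{\widehat x\in W(U')\setminus W(U)\}.
\]
\end{lemma}
\begin{proof}
A longest chain for $U$, possibly empty, is also a chain for $U'$,
because $W(U)\subseteq W(U')$. If $\widehat x\in W(U')\setminus W(U)$,
append the true reply. Its candidate differs from all the others,
which lie in $W(U)$.
\end{proof}

\begin{lemma}[Counting chains]\label{lem:count}
For every fixed pool $\bE$, seed $\rho$, and integer $1\le J\le N$,
\[
 \Ex_{U_N}\Phi(\bE,\rho,U_N)\le J-1+(J+1)^{2Q}\,2^{-JK}.
\]
\end{lemma}
\begin{proof}
A chain $\alpha^1\le\cdots\le\alpha^J$ is determined by specifying,
for each coordinate, when it first becomes one, if ever. So there are
$(J+1)^Q$ chains. Each gives a fixed list of $J$ candidates. If these
are distinct, (L3) bounds the probability that all lie in $W(U_N)$ by
$2^{-JK}$. Hence $\Pr[\Phi\ge J]\le(J+1)^Q2^{-JK}$. Finish with
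$\Phi\le Q+1\le(J+1)^Q$.
\end{proof}

\begin{theorem}[Transfer]\label{thm:transfer}
Suppose the finder has success at least $p>0$ on every satisfiable
compiled input. Put $J=\lceil pN/4\rceil$, and assume
\begin{equation}\label{eq:conditions}
 K\ge2\log(8/p),\qquad Q\le\frac{JK}{4\log(J+1)}.
\end{equation}
Then $\UNSAT(\ell,q)$ has a nondeterministic circuit of size
$(\Lambda^a/p)^{O(1)}$, with an absolute constant in the exponent.
\end{theorem}
\begin{proof}
Let $S=\Lambda^{O(a)}$ be at least $\ell+2$ and at least the size
bound of Lemma~\ref{lem:cert}. Put
\[
 \eta=\frac p{32},\qquad\gamma=\frac\eta{(Q+1)|\Omega|}.
\]
Apply Lemma~\ref{lem:minimax}. Its first alternative is the desired
conclusion, so assume the second. By Lemmas~\ref{lem:monotone}
and~\ref{lem:cert}, for every $\rho$ and all $U\subseteq U'$,
\begin{equation}\label{eq:persist}
 \Ex_{\bE\sim\D^{U'}}\Phi(\bE,\rho,U)
 \ge\Ex_{\bE\sim\D^{U}}\Phi(\bE,\rho,U)-\eta.
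\end{equation}

Sample the chain $(U_0,\ldots,U_N)$ and an independent uniform seed
$\rho$. Given these, sample a pool $\bE_t\sim\D^{U_t}$ for each $t$.
Define
\[
 \varphi_t=\Ex\,\Phi(\bE_t,\rho,U_t).
\]

\paragraph{Each step raises the potential.}
Fix $t\ge1$ and put
$\widehat x=x(\bE_t,\rho,\alpha^*(\bE_t,\rho))$. By (L1) and
\eqref{eq:compile}, the input $H(\bE_t)$ is satisfiable. The success
guarantee and \eqref{eq:compile} give
$\Pr[\widehat x\in W(U_t)]\ge p$. Conditional on $U_t$, the pair
$(\bE_t,\rho)$ is independent of $U_{t-1}$, and hence so is
$\widehat x$. Property (L2) now yields
\[
 \Pr[\widehat x\in W(U_t)\setminus W(U_{t-1})]\ge p/2.
\]
Use Lemma~\ref{lem:extend}, and then use \eqref{eq:persist} with
$U=U_{t-1}$ and $U'=U_t$, conditional on the chain and the seed. We
get
\[
 \varphi_t\ge\Ex\,\Phi(\bE_t,\rho,U_{t-1})+\frac p2
 \ge\varphi_{t-1}-\eta+\frac p2.
\]
Since $\varphi_0\ge0$, it follows that $\varphi_N\ge N(p/2-\eta)$.

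\paragraph{An independent pool keeps the potential.}
Let $\bE'\sim\D^\Omega$ be independent of the chain and the seed. By
\eqref{eq:persist} with $U=U_N$ and $U'=\Omega$,
\begin{equation}\label{eq:lower}
 \Ex\,\Phi(\bE',\rho,U_N)\ge\frac{pN}2-(N+1)\eta\ge\frac{7pN}{16}.
\end{equation}

\paragraph{An independent pool has small potential.}
We have $1\le J\le N$ and $J-1<pN/4$. By \eqref{eq:conditions},
\[
 (J+1)^{2Q}2^{-JK}\le2^{-JK/2}\le p/8.
\]
Condition on $(\bE',\rho)$, which leaves the law of $U_N$ unchanged.
Lemma~\ref{lem:count} gives
\[
 \Ex\,\Phi(\bE',\rho,U_N)<\frac{pN}4+\frac p8\le\frac{6pN}{16}.
\]
This contradicts \eqref{eq:lower}.
\end{proof}

Because $pN/4\le J\le N$, the second condition in
\eqref{eq:conditions} holds whenever
\begin{equation}\label{eq:simple}
 Q\le\frac{pNK}{16\log(N+1)}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $\varepsilon<1$. For a large source length $\ell$, take
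$q=\ell$, $\lambda=1$, and $N=\ell^{\lceil4/\varepsilon\rceil}$. The
ordinary compiler of Lemma~\ref{lem:circuit} has cost $\ell^{O(1)}$,
with $K=N/4$ and $n=2N(\ell+1)$. Write $Q=Q(n)$ and $p=p(n)$. Since
$\ell^2\le N^{\varepsilon/2}$, the hypothesis gives
\[
 Q\le pn^{2-\varepsilon}\le16p\ell^2N^{2-\varepsilon}
 \le16pN^{2-\varepsilon/2}.
\]
For large $\ell$ this implies \eqref{eq:simple}. Also $p\ge n^{-2}$ by
\eqref{eq:main}, so $K\ge2\log(8/p)$. Theorem~\ref{thm:transfer} gives
nondeterministic circuits of size $\ell^{O(1)}$ for
$\UNSAT(\ell,\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cnf}]
Assume $\varepsilon<1$, and use Lemma~\ref{lem:formula} with
$\theta=\varepsilon/12$. Note that $\mu(2-1/d)=1+\mu$ and $\mu\ge1$.
Therefore
\[
 Q\le pN^{(\mu+3\theta)(2-1/d-\varepsilon)}
 \le pN^{1+\mu-\varepsilon+6\theta}
 =pN^{1+\mu-\varepsilon/2}.
\]
Since $NK\ge N^{1+\mu}/4$, inequality \eqref{eq:simple} holds for
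large $\ell$. Again $p\ge n^{-2}$, so $K\ge2\log(8/p)$, and
Theorem~\ref{thm:transfer} gives circuits of size $\ell^{O(1)}$.
\end{proof}

\section{Query counts closer to \texorpdfstring{$n^2$}{n squared}}
\label{sec:closer}

The factor $n^\varepsilon$ in Theorem~\ref{thm:main} pays for the
source assignments. Each of them takes $q$ variables and supports only
$\lambda$ bits of the candidate. The two parts of
Theorem~\ref{thm:log} remove this overhead in different ways.

\begin{proof}[Proof of Theorem~\ref{thm:log}, part 1]
Take $N=q=\ell$ and $\lambda=1$, with the projected compiler of
Lemma~\ref{lem:circuit}. Then $n=2N$, $K=n/8$, and
$J=\lceil pn/8\rceil$. We have $1+pn\le9J$ and $J+1\le2+pn$, so
\[
 \frac{JK}{4\log(J+1)}\ge\frac{\beta(n,p)}{288}\ge Q.
\]
Since $1/p$ is polynomial in $n$, the first condition in
\eqref{eq:conditions} holds for large $\ell$, and
Theorem~\ref{thm:transfer} gives circuits of size $\ell^{O(1)}$.
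\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}, part 2]
Fix $0<\theta\le1$. Given $1\le v\le s$, take
\[
 \ell=s,\qquad q=v,\qquad\lambda=\lceil\theta v\rceil,\qquad
 N=\lambda s2^\lambda,
\]
and use the ordinary compiler of Lemma~\ref{lem:circuit}. Its arity
satisfies
\[
 s\le n=2N(1+v/\lambda)\le4N/\theta.
\]
Hence $K=N/4\ge\theta n/16$. For $J=\lceil pN/4\rceil$ we have
$1+pn\le17J/\theta$ and $J+1\le2+pn$. Therefore
\[
 \frac{JK}{4\log(J+1)}\ge\frac{\theta^2}{1088}\,\beta(n,p).
\]
Both conditions in \eqref{eq:conditions} thus hold once $s$ is large
in terms of $\theta$, uniformly in $v$.

The quantities $n$ and $\Lambda$ are bounded by fixed powers of
$s2^\lambda$, and so is $1/p$. Theorem~\ref{thm:transfer} gives a
nondeterministic circuit for $\UNSAT(s,v)$ of size at most
$(s2^\lambda)^C\le(2s)^C2^{C\theta v}$. Here $C$ depends on the finder
but not on $\theta$. Take $\theta=\min(1,\delta/C)$, and hardwire the
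finitely many small values of $s$.
\end{proof}

\section{Hashing and a converse}\label{sec:converse}

We recall the standard upper bound \cite{VV,BCGL}, in a form that
covers projected circuits and small success probabilities. The basic
fact is that if $X\subseteq\F_2^n$ is nonempty and
$r=\lceil\log|X|\rceil+1$, then a uniform system of $r$ affine
equations has exactly one solution in $X$ with probability at least
$3/16$. Indeed, by pairwise independence this probability is at least
$\nu-\nu^2$, where $\nu=|X|2^{-r}\in(1/4,1/2]$.

\begin{proposition}[Hashing]\label{prop:hash}
For $0<p\le1/2$ there is a parallel finder for projected circuits with
success $p$ and $O(n(1+pn))$ queries.
\end{proposition}
\begin{proof}
A trial chooses $r\in[n+1]$ almost uniformly, and then $r$ random
equations. For each $i\in[n]$ and $u\in\bits$, it asks whether some
element of $\Sol(H)$ satisfies the equations and has $i$th bit $u$.
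Exactly one element survives if and only if there is exactly one
positive reply for each $i$. In that case the replies spell out the
element. A trial succeeds with probability $\Omega(1/n)$, so
$O(1+pn)$ independent trials suffice.
\end{proof}

\begin{corollary}[Equivalence]\label{cor:equivalence}
These three statements are equivalent.
\begin{enumerate}
\item $\coNP\subseteq\NPpoly$.
\item Some deterministic parallel finder for projected circuits makes
$n$ queries and has success one.
\item For some $\varepsilon>0$, some parallel finder for ordinary
circuits makes $O(n^{2-\varepsilon})$ queries and has success $1/2$.
\end{enumerate}
\end{corollary}
\begin{proof}
Assume statement~1. Consider the assertion that $\Sol(H)$ has a
lexicographically first element whose $i$th bit is one. It has
polynomial-size nondeterministic circuits: guess that element and its
auxiliary assignment, and guess a certificate for the $\coNP$
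assertion that no smaller element exists. Substituting $H$ and $i$
into such a circuit gives the $i$th query. The $n$ replies are the
bits of the first element. This proves statement~2, which implies
statement~3. Statement~3 implies statement~1 by
Theorem~\ref{thm:main}, with a smaller $\varepsilon$.
\end{proof}

\section{Isolation and several rounds}\label{sec:extensions}

Define a \emph{general isolator} to be a randomized nonuniform
polynomial-size map from $H$ to a projected circuit $G$ with the same
number of witness variables. It succeeds when $\Sol(G)$ consists of
exactly one element of $\Sol(H)$. This covers the prunings of
\cite{DKMW,BDa} and the explicit filters of \cite{BDb}. It also covers
reductions that output a circuit $G'(w)$ on new variables, together
with an efficient map $g$ that recovers a witness from its unique
solution. For these, take $G(x,w)=G'(w)\wedge[g(w)=x]$.

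\begin{corollary}[The case of $n$ queries]\label{cor:isolation}
Consider a general isolator and its worst-case success on satisfiable
inputs with $n$ witness variables, for all sufficiently large $n$.
\begin{enumerate}
\item Success $\Omega(n^{-\delta})$ on ordinary circuits, for a fixed
$\delta<1$, implies $\coNP\subseteq\NPpoly$.
\item Success $\omega(1/n)$ on ordinary circuits implies the
conclusion of Theorem~\ref{thm:log}, part~2.
\item Success $4096/n$ on projected circuits implies
$\coNP\subseteq\NPpoly$.
\end{enumerate}
\end{corollary}
\begin{proof}
Ask, for each $i\in[n]$, whether $G\wedge x_i$ is satisfiable, and
output the reply vector. This is a finder with $Q=n$ and at least the
same success. For part~1, apply Theorem~\ref{thm:main} with
$\varepsilon=(1-\delta)/2$. For part~2, note that
$\beta(n,p)/n\to\infty$ when $pn\to\infty$. For part~3, use
$4097/\log4098>288$ in Theorem~\ref{thm:log}.
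\end{proof}

Two rounds of queries are much stronger than one, since the first
round can estimate $|\Sol(H)|$. The next result gives the tradeoff.
Consider a finder with $R=R(n)$ rounds, where round $j$ makes $Q_j(n)$
queries that may depend on all earlier replies. Its total size is
still polynomial in $L$. Put
\[
 Q=\sum_{j=1}^RQ_j,\qquad\Pi=\prod_{j=1}^{R-1}(Q_j+1).
\]

\begin{corollary}[Rounds against queries]\label{cor:rounds}
Fix $\varepsilon>0$. If such a finder has success $1/2$ on ordinary
circuits and $1\le\Pi Q\le n^{2-\varepsilon}$ for all sufficiently
large $n$, then $\coNP\subseteq\NPpoly$.
\end{corollary}
\begin{proof}
We use the census method \cite{Hem}. With $\lceil\log\Pi\rceil$ extra
random bits, guess the number $m_j$ of positive replies in each round
$j<R$. All guesses are right with probability at least $1/(2\Pi)$.

Replace query $i$ of round $j$ by the following $\NP$ question. Are
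there vectors $\alpha^1,\ldots,\alpha^{j-1}$, of Hamming weights
$m_1,\ldots,m_{j-1}$, such that, when the finder is run with these
replies, every query marked by a one is satisfiable and query $i$ of
round $j$ is satisfiable? All $Q$ new questions can be asked at once.

Suppose the guesses are right. By induction on $s$, any admissible
$\alpha^s$ lies below the true reply of round $s$ and has the same
weight, so it equals that reply. The new questions therefore return
the true replies of all rounds. We obtain a parallel finder with $Q$
queries and success $p=1/(4\Pi)$. Since $Q\le4pn^{2-\varepsilon}$,
Theorem~\ref{thm:main} applies with $\varepsilon/2$.
\end{proof}

\section{Limits of the method}\label{sec:limits}

The transfer theorem gives a barrier of order $NK/\log N$ at constant
success. Neither a better ladder nor a better count of chains can
raise this above order $n^2/\log n$.

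\begin{proposition}[Height and weight]\label{prop:height}
Every ladder satisfies $N+K\le b$. In particular, $NK\le n^2/4$ for
every compiler.
\end{proposition}
\begin{proof}
By (L2), $\Ex|W(U_t)|=2\,\Ex|W(U_{t-1})|$. With (L1) this gives
$\Ex|W(U_N)|\ge2^N$. Property (L3) with $J=1$ gives
$\Ex|W(U_N)|\le2^{b-K}$. Finally $b\le n$.
\end{proof}

The logarithm arises because one increasing chain can store many more
than $Q$ bits. The following construction is a version of the linear
scheme of Rivest and Shamir \cite{RS}.

\begin{proposition}[Write-once codes]\label{prop:wom}
For $N\ge2$ and $b\ge1$ there is a map $f:\bits^Q\to\bits^b$, with
$Q=O(N+Nb/\log N)$, such that every sequence of $N$ strings in
$\bits^b$ equals $f(\alpha^1),\ldots,f(\alpha^N)$ for some chain
$\alpha^1\le\cdots\le\alpha^N$.
\end{proposition}
\begin{proof}
Put $s=\lceil\log(4N)\rceil$. Index $2^s$ bits by $\F_2^s$, and let
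them represent the sum of the positions that hold a one. Start from
all zeros. To change the sum by $e\ne0$, set both bits of an unused
pair $\{u,u+e\}$. These $2^{s-1}$ pairs are disjoint, and at most
$2(N-1)<2^{s-1}$ bits were set by earlier changes. So an unused pair
exists. Use $\lceil b/s\rceil$ copies of this memory.
\end{proof}

With this decoder and an all-ones reply, the potential is at least
$\min(N,|W(U)|)$ for every $U$, although $Q=O(n^2/\log n)$ when
$N,b\le n$. This does not give a finder with that many queries. It
shows that removing the logarithm would require information about the
replies beyond the existence of the chains \eqref{eq:chain}.

A second limitation concerns input length. An address map has
$B\ge N/4$, so our ladders have at least $NK$ slots. Each slot puts
one source into the description. Our bounds are therefore superlinear
in the number of variables but not in the description length.

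\section{Conclusion and open problems}\label{sec:conclusion}

Unless $\coNP\subseteq\NPpoly$, the two factors of $n$ in parallel
witness finding, one for the unknown number of witnesses and one for
the bits of a witness, must both be paid, up to $n^\varepsilon$. This
holds however the queries are computed from the circuit. The proof
needs no correspondence between the queries on different inputs. It
carries a single certifiable quantity from one input to the next.

We leave the following problems open.
\begin{enumerate}
\item \emph{The exact order.} Does a finder with $o(n^2)$ queries
imply a collapse? The gap is a logarithm for projected circuits and
$n^\varepsilon$ for ordinary ones.
\item \emph{Narrow and short formulas.} For $3$-CNF formulas, can the
exponent $5/3$ be raised to $2$? Is there a superlinear barrier for
formulas with $O(n)$ clauses?
\item \emph{Isolation without recovery.}
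Corollary~\ref{cor:isolation} needs the unique solution of the output
to yield a witness of the input. Can any barrier be proved for
reductions to unique satisfiability that lack this property?
\end{enumerate}

\end{document}
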